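\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-expanding invariant sets]{On non-expanding invariant sets of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Fatou--Shishikura inequality from periodic orbits to arbitrary invariant sets: the Julia set of a rational function of degree $d$ contains at most $2d-2$ pairwise disjoint compact invariant sets on which the function is not expanding. In particular, almost every point of the Julia set tends to one of at most $2d-2$ disjoint indecomposable attractors.
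\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational function of degree $d\ge 2$ with Julia set $J$. Two old questions concern the case when $J$ has positive area.

\begin{conj}[No invariant line field, \cite{MSS}, \cite{MS}]\label{conj:lf}
Unless $f$ is a flexible Latt\`es map, $J$ supports no measurable $f$-invariant line field.
\end{conj}

\begin{prob}[Finiteness, see \cite{Lyprob}]\label{prob:erg}
Is the number of ergodic components of the area measure on $J$ at most $2d-2$?
\end{prob}

Positive area occurs already for quadratic polynomials \cite{BC}, \cite{AL}. The part of $J$ which carries line fields is known to have finitely many ergodic components \cite{MS}. Levin \cite{L} embeds the invariant Beltrami differentials in a finite-dimensional space by means of the critical values, and recovers line fields from the resolvent of the Ruelle--Thurston operator on \emph{fundamental sets} near the postcritical set. These arguments are linear, and they need a line field to start with.

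For interval maps, the analogue of Problem \ref{prob:erg} was solved by Blokh and Lyubich \cite{BL}. For rational maps it has not been known, as far as we are aware, even that the number of pairwise disjoint attractors in $J$ is finite.

The model for such a bound is the Fatou--Shishikura inequality \cite{Sh}: $f$ has at most $2d-2$ non-repelling cycles. See \cite{Ep} for a refinement, and \cite{Ki}, \cite{BCLOS} for polynomial versions, the latter of which also counts wandering branch continua. An attractor, however, need not contain a non-repelling cycle, so we consider the following larger class of sets.

\begin{definition}\label{def:basic}
An \emph{invariant set} is a non-empty compact set $K$ with $f(K)\subset K$. It is \emph{expanding} if, for some $n$, the spherical derivative $\|Df^n\|$ is greater than $1$ everywhere on $K$.
\end{definition}

Examples of non-expanding invariant sets in $J$ are Cremer and parabolic cycles, invariant curves with irrational rotation, the postcritical sets of infinitely renormalizable quadratic polynomials, and the limit set $\omega(x)$ of almost every $x\in J$.

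Every non-expanding invariant set in $J$ meets the closure of some critical orbit; Ma\~n\'e's theorem \cite{Ma} and Lyubich's theorem on typical orbits \cite{Ly} are sharper forms of this. But one critical orbit can accumulate on many disjoint sets, and can even be dense in $J$, so these theorems give no count. Much more is known near a neutral fixed point \cite{Ch}, \cite{DLL}, \cite{PM}, and recent restrictions on the area of invariant and wandering sets are in \cite{Lim26}. We know of no earlier bound on the number of general non-expanding sets.

\medskip

We prove that \emph{pairwise disjoint non-expanding invariant sets in $J$ can always be matched with distinct critical points}. No assumption is made on the recurrence of critical points or on the geometry of the postcritical set. For the family $f_c(z)=z^d+c$ the result reads as follows.

\begin{coro}\label{coro:quadr}
Let $K$ be a non-expanding invariant set in the Julia set $J$ of $f_c$. Then:
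\begin{enumerate}
\item $K$ meets every other non-expanding invariant set in $J$;
\item if $f_c$ has a Cremer or parabolic cycle, then $K$ contains it;
\item if $f_c$ has a Siegel disk, then $K$ contains its whole boundary.
\end{enumerate}
For almost every $x\in J$, these conclusions hold for $K=\omega(x)$.
\end{coro}

The proof is variational. Apart from easy cases, each non-expanding set carries a measure with non-positive Lyapunov exponent. We divide the sphere among these measures so as to minimize a weighted mean of the logarithms of the hyperbolic densities. This problem is convex, so its solution depends continuously on the weights. If there are more measures than critical orbits, the weights can be tuned so that the critical orbits do not obstruct a pullback. Then the preimage of the optimal partition is again optimal. This forces the partition to be invariant, which contradicts Montel's theorem.

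Extremal partitions go back to Jenkins and Strebel \cite{St}. Comparing a configuration with its preimage is the basic step of Thurston's rigidity argument, used in \cite{Ep} and \cite{L}. Our convexity lemma is related to the plurisubharmonic variation of the Poincar\'e metric \cite{Kz}, but we prove it directly.

The main results are Proposition \ref{propmain} and Theorem \ref{thm:main}, stated in Sect.~\ref{MR} and proved in Sects.~\ref{AS}--\ref{PR}. In Sect.~\ref{ROT} we add rotation domains to the count (Theorem \ref{thm:rot}), which gives in particular a new proof of Shishikura's inequality. In Sect.~\ref{APP} we apply the results to attractors and prove Corollary \ref{coro:quadr}.

We settle neither Conjecture \ref{conj:lf} nor Problem \ref{prob:erg}. We obtain the bound of Problem \ref{prob:erg} for ergodic components whose attractors are pairwise disjoint. The method does not separate components whose attractors intersect.

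\section{Invariant sets in the Julia set. Main results}\label{MR}

All measures are Borel probability measures. The Lyapunov exponent of an invariant measure $\nu$ is
$$\chi(\nu)=\int\log\|Df\|\,d\nu .$$

\begin{prop}\label{propmain}
Let $Y\subset\hat\C$ be a closed set which has at least three points and contains all critical values of $f$. Let $W$ be a finite set such that
$$f(Y)\subset Y\cup W .$$
Let $\nu_1,\dots,\nu_r$ be ergodic invariant measures with $\chi(\nu_i)\le 0$, whose supports are pairwise disjoint subsets of $J\setminus(Y\cup W)$. Then $r\le \#W$.
\end{prop}

The orbit of a point $c$ is $\{f^n(c):n\ge 0\}$. Call two critical points \emph{equivalent} if their orbits intersect, and let $N(f)$ be the number of equivalence classes. Then $N(f)\le 2d-2$, and $N(f)\le d$ if $f$ is a polynomial.

\begin{theorem}\label{thm:main}
Let $K_1,\dots,K_r$ be pairwise disjoint non-expanding invariant sets in $J$. Then there are pairwise non-equivalent critical points $c_1,\dots,c_r$ such that the closure of the orbit of $c_i$ meets $K_i$.

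Consequently, if $f$ has $a$ attracting cycles, then
$$r+a\le N(f)\le 2d-2 .$$
For a polynomial, $r\le d-1$.
\end{theorem}

Superattracting cycles are counted as attracting. Here is a consequence for invariant curves. It applies to the degenerate Herman rings constructed in \cite{Lim} and \cite{Ya}.

\begin{coro}\label{coro:curves}
$J$ contains at most $2d-2$ cycles of Jordan curves on which the return map is conjugate to an irrational rotation.
\end{coro}

\begin{proof}
The union of such a cycle is a minimal set, so two such unions coincide or are disjoint. It is not expanding, since close points on it stay close under all iterates.
\end{proof}

\begin{remark}\label{rem:sharp}
The bound $2d-2$ is attained already by Cremer cycles \cite{Sh}. Disjointness cannot be weakened to the requirement that the measures be distinct: the postcritical set of a real quadratic polynomial can carry infinitely many ergodic measures with zero exponent \cite{CR}.
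\end{remark}

\section{Parametrizing optimal partitions}\label{AS}

In this section $Y$ is a closed set with at least three points, and $\nu_1,\dots,\nu_r$ are measures whose supports $S_1,\dots,S_r$ are disjoint from each other and from $Y$. No dynamics is involved.

Fix three points of $Y$. Scale the spherical metric so that it is dominated by the hyperbolic metric of the complement of these points. For an open set $G\subset\hat\C\setminus Y$ and $x\in G$, let $G(x)$ be the component of $G$ containing $x$. Let $\lambda_G(x)\ge 1$ be the density at $x$ of the hyperbolic metric of $G(x)$ with respect to the spherical one. Put $\lambda_G(x)=\infty$ for $x\notin G$. We write $G_n\to G$ if the complements converge in the Hausdorff metric; every sequence has a convergent subsequence. We use three standard facts.

\begin{itemize}
\item[(H1)] If $G\subset G'$, then $\lambda_G\ge\lambda_{G'}$. The inequality is strict at $x\in G$ unless $G(x)=G'(x)$.
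\item[(H2)] If $G_n\to G$, then $\lambda_{G_n}\to\lambda_G$ pointwise in $[1,\infty]$, see \cite{He}.
\item[(H3)] If $x\in G$ is at distance $\delta$ from the complement of $G$, then
$$C^{-1}\delta^{-1/2}\le\lambda_G(x)\le C\delta^{-1},$$
where $C$ depends only on the three fixed points.
\end{itemize}
For (H3), compare $G$ with an inscribed disk, and with the sphere punctured at the nearest boundary point and at two of the three fixed points.

Let
$$X_i=\hat\C\setminus\Big(Y\cup\bigcup_{j\ne i}S_j\Big).$$

\begin{definition}\label{def:part}
A \emph{partition} is a tuple $D=(D_1,\dots,D_r)$ of pairwise disjoint open sets $D_i\subset X_i$. They may be empty and need not fill the sphere.

A \emph{weight} is a point $\alpha$ of the simplex $\Delta=\{\alpha_i\ge0,\ \sum\alpha_i=1\}$. An index $i$ is \emph{active} if $\alpha_i>0$. For $0\le\eps\le 1/2$, the \emph{energy} of $D$ is
$$\cE_{\alpha,\eps}(D)=\sum_{i\ \mathrm{active}}\alpha_i\int\Theta_\eps(\log\lambda_{D_i})\,d\nu_i,\qquad \Theta_\eps(s)=s+\eps e^{-s}.$$

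A partition of minimal energy is \emph{optimal}. A partition is \emph{reduced} if $D_i=\emptyset$ for inactive $i$, and every component of $D_i$ has positive $\nu_i$-measure for active $i$.
\end{definition}

On $[0,\infty)$ the function $\Theta_\eps$ is non-negative, strictly increasing and convex. It is strictly convex if $\eps>0$, which is the only purpose of $\eps$. Finite energy implies $\nu_i(D_i)=1$ for active $i$. Any partition can be reduced, without changing its energy, by discarding components.

\begin{lemma}\label{l:compact}
Optimal partitions exist and have finite energy. If $(\alpha^n,\eps^n)\to(\alpha,\eps)$ and $D^n$ is optimal for $(\alpha^n,\eps^n)$, then a subsequence of $D^n$ converges to a partition which is optimal for $(\alpha,\eps)$.
\end{lemma}

\begin{proof}
Let $e(\alpha,\eps)$ be the infimum of the energy. It is finite, because small neighborhoods of the sets $S_i$ form a partition.

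We first show that $e$ is upper semicontinuous. Let $D$ have finite energy for $(\alpha,\eps)$. For each inactive $j$, replace $D_j$ by the open $\delta$-neighborhood of $S_j$. Remove the closures of these neighborhoods from the active sets $D_i$. For small $\delta$ this gives a partition $D^\delta$. For active $i$ we have $D_i^\delta\to D_i$ as $\delta\to 0$, and by (H3)
$$\log\lambda_{D_i^\delta}\le 2\log\lambda_{D_i}+C'\quad\text{on }S_i,$$
with $C'$ independent of $\delta$. By (H2) and dominated convergence, $\cE_{\alpha,\eps}(D^\delta)\to\cE_{\alpha,\eps}(D)$. All $r$ integrals are finite for $D^\delta$, so its energy is a continuous function of the parameters. Upper semicontinuity follows.

Now let $(\alpha^n,\eps^n)\to(\alpha,\eps)$ and $\cE_{\alpha^n,\eps^n}(D^n)\le e(\alpha^n,\eps^n)+o(1)$. Passing to a subsequence, $D^n_i\to D_i$ for all $i$, and $D$ is a partition. By (H2) and Fatou's lemma,
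$$\cE_{\alpha,\eps}(D)\le\liminf e(\alpha^n,\eps^n)\le e(\alpha,\eps).$$
This proves both claims.
\end{proof}

\begin{lemma}\label{l:full}
Let $D$ be reduced and optimal, and let $G$ be a component of $D_i$. Then $\pi_1(G)\to\pi_1(X_i)$ is injective.
\end{lemma}

\begin{proof}
Otherwise some boundary curve of a compact subsurface of $G$ bounds a closed disk $Q\subset X_i$ which is not contained in $G$. For $j\ne i$, every component of $D_j$ meets $S_j$, which lies outside $Q$, and misses $\partial Q\subset D_i$. Hence it misses $Q$. So replacing $D_i$ by $D_i\cup Q$ gives a partition. By (H1) its energy is smaller, because $\nu_i(G)>0$. This is a contradiction.
\end{proof}

Convexity of the energy comes from the next lemma. Let $G_1,G_2\subset\C$ be bounded simply connected domains containing $0$. Let $g_k$ be the Green function of $G_k$ with pole at $0$, so that
$$g_k(z)=\log(R_k/|z|)+o(1)\quad\text{as }z\to0,$$
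where $R_k$ is the conformal radius. Let $H$ be the component of $G_1\cap G_2$ containing $0$. For $z\in G_k$, let $\omega_k(z)$ be the probability that Brownian motion started at $z$ visits $H$ before leaving $G_k$. Let $G_k'$ be the component of $\{\omega_k>1/2\}$ containing $H$. Finally, let $\Sigma$ be obtained by gluing $G'_1$ to $G'_2$ along $H$, and only along $H$.

\begin{lemma}\label{l:glue}
$\Sigma$ is a simply connected hyperbolic Riemann surface. Its conformal radius $R_\Sigma$ at $0$ satisfies
$$\log R_\Sigma\ge\frac{\log R_1+\log R_2}{2}+\frac1{8\pi}\int_H|\nabla(g_1-g_2)|^2 .$$
\end{lemma}

\begin{proof}
The function $\omega_k$ is positive and superharmonic on $G_k$. It equals $1$ on $H$ and is harmonic off $\overline H$. It is continuous, because the connected set $H$ is non-thin at every point of its closure; see \cite{Do} for these facts. By the minimum principle, $G_k'$ is simply connected.

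No point of $\partial H$ lies in both $G_1$ and $G_2$, so $\Sigma$ is Hausdorff. It is simply connected by van Kampen's theorem, and hyperbolic because it maps to $G_1\cup G_2$.

\emph{Step 1.} Fix $k$ and omit it from the notation. Put
$$v=(2\omega-1)_+,\qquad \gamma=g/\omega,\qquad u=v\gamma .$$
Then $0\le v\le\omega$, so $0\le u\le g$. Also $u=g$ on $H$. A bounded superharmonic function is locally in $W^{1,2}$, and almost everywhere we have
\begin{align*}
|\nabla g|^2&=\omega^2|\nabla\gamma|^2+\nabla\omega\cdot\nabla(\omega\gamma^2),\\
|\nabla u|^2&=v^2|\nabla\gamma|^2+2\,\nabla\omega\cdot\nabla(v\gamma^2).
\end{align*}
Hence
\begin{equation}\label{picone}
2|\nabla g|^2-(1+\mathbf 1_H)|\nabla u|^2\ge 2\,\nabla\omega\cdot\nabla\big((\omega-v)\gamma^2\big),
\end{equation}
both sides being zero on $H$.

The same computation applies with $(g-\delta)_+$ in place of $g$. In that case $(\omega-v)\gamma^2$ is non-negative, vanishes on $H$ and has compact support in $G$. So the integral of the right side of \eqref{picone} is non-negative, by superharmonicity. Let $\delta\to0$ and use Fatou's lemma. For a small disk $\D_t=\{|z|<t\}\subset H$ we get
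\begin{equation}\label{energy}
\int_{G\setminus\D_t}(1+\mathbf 1_H)|\nabla u|^2\le 2\int_{G\setminus\D_t}|\nabla g|^2=4\pi\log\frac Rt+o(1),\qquad t\to0.
\end{equation}

\emph{Step 2.} Restrict $u_k$ to $G_k'$ and extend it by zero to the rest of $\Sigma$. The extension is continuous off $0$. Indeed, a boundary point of $G_k'$ in $\Sigma$ lies over $\partial H\cap\partial G_k$, where $g_k$ vanishes. The sets $\{u_k\ge\delta\}$, $\delta>0$, are compact.

Put $U=(u_1+u_2)/2$ and
$$\ell=\frac{\log R_1+\log R_2}2,\qquad I=\int_H|\nabla(g_1-g_2)|^2 .$$
On $H$ we have
$$|\nabla U|^2=\tfrac12|\nabla u_1|^2+\tfrac12|\nabla u_2|^2-\tfrac14|\nabla(g_1-g_2)|^2,$$
and $|\nabla U|^2=\frac14|\nabla u_k|^2$ almost everywhere on $G'_k\setminus H$. So \eqref{energy} gives
\begin{equation}\label{upper}
\int_{\Sigma\setminus\D_t}|\nabla U|^2\le 2\pi(\ell-\log t)-\frac I4+o(1).
\end{equation}

Let $g_\Sigma$ be the Green function of $\Sigma$ with pole at $0$. The function $U-g_\Sigma$ has finite Dirichlet integral and zero boundary values. It is harmonic near $0$, with value $\ell-\log R_\Sigma$ at $0$. Therefore
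$$\int_\Sigma\nabla g_\Sigma\cdot\nabla(U-g_\Sigma)=2\pi(\ell-\log R_\Sigma),$$
and so
$$\int_{\Sigma\setminus\D_t}|\nabla U|^2\ge 2\pi\log\frac{R_\Sigma}t+4\pi(\ell-\log R_\Sigma)+o(1).$$
Comparison with \eqref{upper} gives $\log R_\Sigma\ge\ell+I/8\pi$.
\end{proof}

For $x\in G$, let $\pi^G_x:\D\to G(x)$ be a universal covering with $\pi^G_x(0)=x$.

\begin{prop}\label{unique}
Let $A$ and $B$ be reduced optimal partitions for the same $(\alpha,\eps)$, and let $i$ be active.
\begin{enumerate}
\item For $\nu_i$-almost every $x$ there is $\kappa_x\ne0$ such that
$$\pi_x^{B_i}(\zeta)=\pi_x^{A_i}(\kappa_x\zeta)\quad\text{near }\zeta=0 .$$
\item If $\eps>0$, or if $\nu_i$ has no atoms, then $A_i=B_i$.
\end{enumerate}
In particular, for $\eps>0$ the reduced optimal partition is unique.
\end{prop}

\begin{proof}
We construct a partition halfway between $A$ and $B$. For $z\in A_j$, let $a_j(z)$ be the probability that Brownian motion started at $z$ visits $A_j\cap B_j$ before leaving $A_j$. Define $b_j$ on $B_j$ in the same way. These functions are lower semicontinuous, so
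$$M_j=\{z\in A_j:a_j(z)>1/2\}\cup\{z\in B_j:b_j(z)>1/2\}$$
is an open subset of $X_j$.

Let $z\in A_j\cap B_k$ with $j\ne k$. A path from $z$ which visits $B_j$ before leaving $A_j$ must leave $B_k$ while it is still in $A_j$. Such a path cannot visit $A_k$ before leaving $B_k$. Hence $a_j(z)+b_k(z)\le1$. It follows that the sets $M_j$ are pairwise disjoint, so $M$ is a partition.

Let $x\in A_i\cap B_i$, and put $\pi=\pi_x^{X_i}$. Let $G_1$ and $G_2$ be the components of $\pi^{-1}(A_i)$ and $\pi^{-1}(B_i)$ containing $0$. By Lemma \ref{l:full} they are simply connected, so they are universal covers of $A_i(x)$ and $B_i(x)$. Apply Lemma \ref{l:glue} to them.

By conformal invariance of Brownian motion, $\omega_1\le a_i\circ\pi$ and $\omega_2\le b_i\circ\pi$. Thus $\pi$ induces a holomorphic map $\Sigma\to M_i$. The Schwarz lemma and Lemma \ref{l:glue} give
\begin{equation}\label{mid}
\log\lambda_{M_i}(x)\le\frac{\log\lambda_{A_i}(x)+\log\lambda_{B_i}(x)}2-\frac1{8\pi}\int_H|\nabla(g_1-g_2)|^2 .
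\end{equation}
This holds $\nu_i$-almost everywhere, for every active $i$. On the other hand, the energy of $M$ is at least the common energy of $A$ and $B$. Since $\Theta_\eps$ is convex and strictly increasing, the integral in \eqref{mid} vanishes for $\nu_i$-almost every $x$. If $\eps>0$, strict convexity gives in addition $\lambda_{A_i}(x)=\lambda_{B_i}(x)$ almost everywhere.

When the integral vanishes, $g_1-g_2$ is constant near $0$. So the Riemann maps of $G_1$ and $G_2$ differ near $0$ by a linear change of variable. This proves (1), with $|\kappa_x|=\lambda_{A_i}(x)/\lambda_{B_i}(x)$.

If $|\kappa_x|=1$, then $A_i(x)=B_i(x)$. If $|\kappa_x|\ne1$, then one of $G_1,G_2$ is a disk of finite radius, centered at $0$, in the hyperbolic metric of the other. Such a disk has only one center. Hence each component of $A_i$ or $B_i$ can be the smaller one for at most one such $x$, and these points $x$ form a countable set.

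So under either assumption in (2), $A_i(x)=B_i(x)$ for $\nu_i$-almost every $x$. As both partitions are reduced, $A_i=B_i$.
\end{proof}

\section{Invariant sets in the Julia set. Proofs of the main results}\label{PR}

\subsection{Proof of Proposition \ref{propmain}}

Let $Y$, $W$ and $\nu_i$ be as in the proposition, except that we do not yet assume that the supports $S_i$ lie in $J$. This generality is needed in Sect.~\ref{ROT}. Each $S_i$ is invariant and contains no critical values, so it contains no critical points.

\begin{lemma}\label{l:balance}
If $r>\#W$, then there are a weight $\alpha$ and a reduced optimal partition $D$ for $(\alpha,0)$ such that $D_i\cap W=\emptyset$ for all $i$.
\end{lemma}

\begin{proof}
For a partition with $\nu_i(D_i)=1$, put
$$L_i(D)=\int\min\Big\{1,\ \log\frac{\lambda_{D_i\setminus W}}{\lambda_{D_i}}\Big\}\,d\nu_i\in[0,1].$$
By (H1), $L_i(D)>0$ if and only if $W$ meets a component of $D_i$ of positive measure. By (H2), $L_i(D^n)\to L_i(D)$ whenever $D^n\to D$ and $\nu_i(D_i^n)=\nu_i(D_i)=1$.

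Fix $\eps>0$, and let $D(\alpha)$ be the unique reduced optimal partition for $(\alpha,\eps)$. Put $\phi_i(\alpha)=\alpha_iL_i(D(\alpha))$ if $\alpha_i>0$, and $\phi_i(\alpha)=0$ otherwise. The function $\phi_i$ is continuous on $\Delta$. Where $\alpha_i>0$, this follows from Lemma \ref{l:compact} and uniqueness, because reduction does not change $L_i$. Where $\alpha_i=0$, it follows from $0\le\phi_i\le\alpha_i$.

The sets $D_i(\alpha)$ are disjoint, so at most $\#W<r$ of the numbers $\phi_i(\alpha)$ are positive. Suppose that they never all vanish. Then
$$\alpha\mapsto\frac{(\phi_1(\alpha),\dots,\phi_r(\alpha))}{\phi_1(\alpha)+\dots+\phi_r(\alpha)}$$
is a continuous map of $\Delta$ which sends every face into itself and omits the barycenter. This is impossible, since a continuous map preserving all faces is onto. Hence there is $\alpha^\eps$ at which all $\phi_i$ vanish.

Let $\eps\to0$ along a sequence such that $\alpha^\eps\to\alpha$ and the corresponding partitions converge. By Lemma \ref{l:compact} the limit is optimal for $(\alpha,0)$. It satisfies $L_i=0$ for every active $i$. Its reduction is the required partition.
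\end{proof}

\begin{lemma}\label{l:inv}
Let $\alpha$ and $D$ be as in Lemma \ref{l:balance}, and let $i$ be active. Then $\nu_i(J)=0$. If $\nu_i$ has no atoms, then also $f(D_i)\subset D_i$.
\end{lemma}

\begin{proof}
Put $B_j=f^{-1}(D_j)$ for all $j$. These open sets are pairwise disjoint. Since $f(Y)\subset Y\cup W$ and $D_j$ misses $Y\cup W$, the set $B_j$ misses $Y$. Since $f(S_k)\subset S_k$, it misses $S_k$ for $k\neq j$. So $B$ is a partition.

As $D_j$ contains no critical values, $f:B_j\to D_j$ is a covering. Hence $\lambda_{B_j}=\|Df\|\cdot\lambda_{D_j}\circ f$ on $B_j$. By invariance of the measures,
$$\cE_{\alpha,0}(B)=\cE_{\alpha,0}(D)+\sum_j\alpha_j\chi(\nu_j)\le\cE_{\alpha,0}(D).$$
Thus $B$ is optimal too. We apply Proposition \ref{unique} to $D$ and the reduction of $B$.

Suppose that $\nu_i$ has no atoms. By part (2), $D_i\subset B_i$, that is, $f(D_i)\subset D_i$. Since $D_i$ omits three points, it lies in the Fatou set by Montel's theorem. So $\nu_i(J)=0$.

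Otherwise, by ergodicity, $\nu_i$ is carried by a cycle. Let $x$ be a point of this cycle. The map $f\circ\pi_x^{B_i}$ is a universal covering of $D_i(f(x))$. By part (1), $f$ is therefore linear near $x$ in the local coordinates $\pi_x^{D_i}$ and $\pi_{f(x)}^{D_i}$. So the cycle is linearizable. Its multiplier has modulus at most $1$, because $\chi(\nu_i)\le0$. Hence the cycle lies in the Fatou set, and again $\nu_i(J)=0$.
\end{proof}

Every weight has an active index. So if $r>\#W$, then some $\nu_i$ is not supported in $J$. This proves Proposition \ref{propmain}. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:hall}

If a critical orbit meets $K_i$, assign its class to $K_i$. Different sets receive different classes in this way, because the $K_i$ are disjoint and invariant. Let $I_0$ be the set of the remaining indices.

For $i\in I_0$, the set $K_i$ contains no critical points, so $\log\|Df\|$ is continuous on it. For every $n$ there is $x_n\in K_i$ with $\|Df^n(x_n)\|\le1$. Any weak limit of the measures $\frac1n\sum_{k<n}\delta_{f^k(x_n)}$ is invariant and has non-positive exponent. By ergodic decomposition, $K_i$ carries an ergodic measure $\nu_i$ with $\chi(\nu_i)\le 0$.

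Call a class of critical points \emph{free} if its orbits are infinite and meet none of $K_1,\dots,K_r$. Call a free class \emph{adjacent} to $i\in I_0$ if the closures of its orbits meet $K_i$. We need to assign distinct adjacent classes to the indices in $I_0$. By Hall's marriage theorem, it suffices to show the following for every non-empty $I\subset I_0$: the number $p$ of classes adjacent to some index in $I$ is at least $\#I$.

In each of these $p$ classes choose a point $w$ common to all the orbits, so far along them that $w=f^{n_c}(c)$ with $n_c\ge4$ for every $c$ in the class. Let $W$ be the set of the chosen points. Let $Y$ be the union of
\begin{itemize}
\item the points $f^k(c)$, $1\le k<n_c$, for $c$ in these $p$ classes, and
\item the closures of the orbits of $f(c)$, for all other critical points $c$.
\end{itemize}
Then $Y$ is closed, contains the critical values, and satisfies $f(Y)\subset Y\cup W$.

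The set $Y$ has at least three points. This is clear if $p\ge1$. If $p=0$, then $Y$ is the postcritical set. A map with at most two postcritical points is conjugate to $z^{\pm d}$, whose Julia set is expanding, and this would force $I=\emptyset$.

Next, $Y\cup W$ misses $K_i$ for $i\in I$. Indeed, no critical orbit meets $K_i$. The closure of an orbit which is not free is contained in the union of a finite part of that orbit and at most one set $K_j$, $j\notin I_0$. The closure of a free orbit which is not adjacent to $i$ misses $K_i$ by definition.

Proposition \ref{propmain}, applied to the measures $\nu_i$, $i\in I$, now gives $\#I\le\#W=p$. This proves the first assertion.

Every attracting cycle attracts a critical point. The closure of the orbit of that point misses $J$, so its class has not been used. Hence $r+a\le N(f)$. For a polynomial, $a\ge1$ and $N(f)\le d$. \qed

\section{Rational maps with rotation domains}\label{ROT}

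Boundaries of different rotation domains may intersect, so these domains are not all counted by Theorem \ref{thm:main}. They can be included as follows.

\begin{theorem}\label{thm:rot}
Let $K_1,\dots,K_r$ be pairwise disjoint non-expanding invariant sets in $J$, and let $f$ have $a$ attracting cycles. Consider $s$ cycles of Siegel disks and $h$ cycles of Herman rings. Assume that no boundary component of any of these domains is contained in $K_1\cup\dots\cup K_r$. Then
$$r+a+s+2h\le N(f)\le 2d-2 .$$
\end{theorem}

When the $K_i$ are the Cremer and parabolic cycles, the assumption holds automatically and we recover the inequality of \cite{Sh}.

\begin{proof}
We follow Sect.~\ref{ss:hall} and describe what has to be added.

In each of the given cycles of domains choose a compact invariant \emph{core}. It consists of one closed subdisk or subannulus in each domain, bounded by invariant circles. A critical orbit which enters the cycle stays on one cycle of invariant circles, or on the cycle of centers. So we can take the core large enough to contain all points of critical orbits that lie in these domains.

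Removing the cores leaves annuli, which we call \emph{ends}. They form $s+2h$ cycles. Add to $I_0$ a new index for each cycle of ends. For a new index $i$, let $\nu_i$ be the invariant measure on a cycle of invariant circles inside these ends. It is ergodic, has no atoms, and has exponent zero. Let $\Gamma_i\subset J$ be the union of the boundary components of the rotation domains at these ends. Call a free class adjacent to $i$ if the closures of its orbits meet $\Gamma_i$.

As before, it suffices to check Hall's condition $p\ge\#I$. Define $Y$ and $W$ as in Sect.~\ref{ss:hall}, and add the cores to $Y$. The ends are disjoint from $Y\cup W$.

Suppose that $p<\#I$. Apply Lemmas \ref{l:balance} and \ref{l:inv} to the measures $\nu_i$, $i\in I$. Every active index $i$ is then a new one, and $D_i$ lies in the Fatou set. Each component of $D_i$ meets $S_i$ and misses the cores, so it lies in an end. By optimality and (H1), $D_i$ is the union of the whole corresponding cycle of ends. We show that this partition cannot be optimal.

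Fix an active index $i$. The part of $\Gamma_i$ lying in $Y\cup\bigcup_j S_j$ is contained in the union of a finite set and $K_1\cup\dots\cup K_r$. The boundary components are non-degenerate continua, so the assumption of the theorem gives a point $b\in\Gamma_i$ outside the closed set $Y\cup\bigcup_j S_j$.

Let $N$ be a small disk around $b$, with coordinate $z$. For $\xi\in C_c^\infty(N)$ and small real $t$, the diffeomorphism $h_t=z+t\xi$ takes $D$ to another partition. We compute the derivative of the energy at $t=0$.

Let $T$ be a component of an active set $D_j$. Map it conformally by $\zeta$ onto $\{1<|\zeta|<e^m\}$, with $|\zeta|=1$ on the core. On $T$ the measure $\nu_j$ is uniform on a circle $|\zeta|=e^\sigma$. If $N$ is small enough, it misses $\{|\zeta|\le e^{\sigma'}\}$ for some $\sigma'>\sigma$.

Let $\zeta_t$ and $m_t$ be the same objects for $h_t(T)$. By the Ahlfors--Bers theory \cite{Ah}, they can be chosen to depend smoothly on $t$, and
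$$\dot m=\frac1\pi\re\int_T\bar\partial\xi\,\Big(\frac{\zeta'}\zeta\Big)^2 .$$
The hyperbolic metric of $h_t(T)$ is
$$\frac{\pi\,|d\log\zeta_t|}{m_t\sin\big(\pi\log|\zeta_t|/m_t\big)} .$$
On $\{1<|\zeta|<e^{\sigma'}\}$ we have $\log\zeta_t=\log\zeta+tv+O(t^2)$, where $v$ is single-valued and holomorphic, with $\re v=0$ on $|\zeta|=1$. Hence both $\re v$ and $\zeta\,dv/d\zeta$ have zero mean on the circle $|\zeta|=e^\sigma$.

So the derivative of $\int_T\log\lambda_{h_t(T)}\,d\nu_j$ equals $\nu_j(T)$ times the derivative of $-\log\big(m_t\sin(\pi\sigma/m_t)\big)$. This is a negative multiple of $\dot m$, because $\sin y>y\cos y$ for $0<y<\pi$.

Summing over the finitely many annuli $T$, we see that optimality implies
$$\re\int_N\bar\partial\xi\cdot\varphi=0\quad\text{for all }\xi\in C_c^\infty(N).$$
Here $\varphi=c_T(\zeta'/\zeta)^2$ on each $T$, with constants $c_T>0$, and $\varphi=0$ elsewhere. The function $\varphi$ is integrable. Replacing $\xi$ by $\sqrt{-1}\,\xi$ and using Weyl's lemma, we find that $\varphi$ agrees almost everywhere on $N$ with a holomorphic function.

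This function is not identically zero, since $N$ meets an end in $D_i$. But a cycle of rotation domains has non-periodic preimage components, and these accumulate at every point of $J$. So $\varphi$ vanishes on a non-empty open subset of $N$. This is a contradiction.
\end{proof}

\section{An application}\label{APP}

We say that an invariant set $K\subset J$ \emph{attracts positive area} if the set $\{x\in J:\omega(x)\subset K\}$ has positive area. The next fact is well known.

\begin{lemma}\label{l:null}
For almost every $x\in J$, the set $\omega(x)$ is not expanding.
\end{lemma}

\begin{proof}
If $\omega(x)$ is expanding, then the orbit of $x$ enters one of the countably many compact sets
$$E=\{z\in J:\ \|Df^n(f^j(z))\|\ge1+1/k\ \text{ for all }j\ge0\},\qquad n,k\ge 1.$$
So it suffices to show that each $E$ has zero area.

The set $E$ is forward invariant and contains no critical points. It has no interior, since otherwise it would be the whole sphere. By compactness, every disk of a fixed small radius centered on $E$ contains a disk of definite size which misses $E$. These disks can be pulled back along orbits in $E$ to arbitrarily small scales, with bounded distortion. Hence $E$ has no density points.
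\end{proof}

Assume that $J$ has positive area. Following Milnor \cite{Mi}, let $\Lambda$ be the \emph{likely limit set}: the smallest closed set which contains $\omega(x)$ for almost every $x\in J$. It is invariant, because $f^{-1}(\Lambda)$ also contains almost every $\omega(x)$. Call an invariant set \emph{indecomposable} if it is not the union of two disjoint invariant sets.

\begin{theorem}\label{thm:attr}
Let $J$ have positive area.
\begin{enumerate}
\item A family of pairwise disjoint invariant sets in $J$, each attracting positive area, has at most $2d-2$ members. For a polynomial it has at most $d-1$.
\item $\Lambda$ is, in a unique way, a disjoint union of indecomposable invariant sets $A_1,\dots,A_m$, and $m\le 2d-2$. Each $A_i$ attracts positive area, and almost every point of $J$ tends to one of them.
\item There are pairwise non-equivalent critical points $c_1,\dots,c_m$ such that the closure of the orbit of $c_i$ meets $A_i$.
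\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{l:null}, a set which attracts positive area is not expanding. So (1) follows from Theorem \ref{thm:main}, and so does (3) once (2) is proved.

Suppose that $\Lambda$ is a disjoint union of invariant sets $A_1,\dots,A_m$. Choose disjoint neighborhoods $U_i$ of the $A_i$ with $f(U_i)\cap U_j=\emptyset$ for $i\ne j$. Almost every orbit in $J$ eventually stays in $\bigcup U_i$, hence in a single $U_i$, and so tends to $A_i$. By the minimality of $\Lambda$, each $A_i$ attracts positive area. Thus $m\le2d-2$ by (1).

A decomposition with the largest $m$ has indecomposable pieces. Intersecting two such decompositions shows that they coincide.
\end{proof}

In particular, among any $2d-1$ disjoint completely invariant subsets of $J$ of positive area, there are two whose likely limit sets intersect. Also, a fundamental set in the sense of \cite{L} contains at most $2d-2$ disjoint compact invariant sets of positive area, whether or not they carry line fields.

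\medskip

\noindent{\bf Proof of Corollary \ref{coro:quadr}.}
For $f_c$ we have $N(f_c)=2$, and $\infty$ is an attracting fixed point. So Theorem \ref{thm:main} gives (1). Item (2) follows by applying (1) to the cycle, which is a non-expanding invariant set in $J$.

If $K$ does not contain the boundary of a Siegel disk, then by invariance it contains the boundary of no disk in the same cycle. Theorem \ref{thm:rot} would then give $3\le N(f_c)$, which proves (3). The last assertion follows from Lemma \ref{l:null}. \qed

\end{document}
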